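\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\newcommand{\Ent}{{\rm Ent}}
\newcommand{\one}{\mathbf 1}

\numberwithin{equation}{section}

\begin{document}

\title[Hardy inequality and noisy vortices]{Exponential Hardy inequality and mean-field limit for noisy vortices with super-Coulomb interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Hardy inequality, propagation of chaos, Riesz interaction, surface quasi-geostrophic equation, fractional Laplacian}

\subjclass[2020]{60K35 (primary), 35Q35, 46E35, 60H10 (secondary)}

\begin{abstract}
We prove propagation of chaos for vortices on the $d$-dimensional torus that interact through the Riesz potential $|x|^{-s}$, with no cutoff, and are driven by independent $\alpha$-stable or Brownian noises, provided that $0<s<\frac{d+\alpha}{2}$. For Brownian noise in dimension two this is the whole range $0<s<2$ of the generalized surface quasi-geostrophic equations, and the relative entropy stays bounded uniformly in time and in the number of vortices.
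\end{abstract}

\maketitle

\section{Introduction}

We study the behaviour as $N\to\infty$ of the system of vortices
\begin{equation}
\label{sys}
\tag{$\star$}
dX^i_t=\frac1N\sum_{j\neq i}K(X^i_t-X^j_t)\,dt+dZ^i_t,\qquad i=1,\dots,N,
\end{equation}
on the torus $\Pi^d=\mathbb R^d/\mathbb Z^d$, $d\geq2$. The $Z^i$ are independent L\'evy processes with generator $-\sigma A$, where
$$
A:=(-\Delta)^{\frac\alpha2},\qquad 0<\alpha\leq2,\qquad \sigma>0.
$$
The interaction is conservative:
\begin{equation}
\label{kernel}
\tag{$\star\star$}
K=J\nabla g,\qquad \kappa^{-1}|x|^{-s}\leq g(x)\leq\kappa|x|^{-s},\qquad|\nabla g(x)|\leq\kappa|x|^{-s-1}.
\end{equation}
Here $J$ is a constant antisymmetric matrix, $g$ is even and smooth off the origin, $|x|$ is the distance to the origin in $\Pi^d$, and $0<s<d$. The model example is the periodic Riesz potential plus a constant. The vortices are expected to become independent, with common density $\rho_t$ solving
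\begin{equation}
\label{pde}
\tag{$\star\star\star$}
\partial_t\rho+\sigma A\rho+(K\ast\rho)\cdot\nabla\rho=0,\qquad K\ast\rho:=J(g\ast\nabla\rho).
\end{equation}
For $d=2$ this is the dissipative generalized surface quasi-geostrophic (SQG) equation. The value $s=1$ gives SQG itself. The limiting case $g\sim-\log|x|$, $\alpha=2$ is the Navier--Stokes equation.

Let us recall what is known. We refer to \cite{R} for a recent survey.

\begin{enumerate}
\item[(a)] Without noise, the modulated energy method gives the mean-field limit for Riesz potentials with any $s<d$ \cite{Se,NRS}. With Brownian noise, the same range is covered for repulsive \emph{gradient} flows, by means of the modulated free energy \cite{BJW,CRS}. That method relies on the gradient structure. See also \cite{LL} on three-dimensional Coulomb particles.

\item[(b)] For \emph{conservative} flows with Brownian noise, the modulated energy applies in the sub-Coulomb range $s<d-2$ \cite{RS}. The planar logarithmic case is treated in \cite{O,FHM,JW,GLM}. The method of \cite{JW} asks for $K$ to be the divergence of a bounded matrix.

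\item[(c)] Other methods use little structure but restrict the size of $K$. The duality method of \cite{BDJ} needs $K\in L^2$. The hierarchy estimates of \cite{BJS} need $K\in L^p$, $p>1$, and a short time interval. In the plane, the multiscale method of \cite{NS} reaches the whole life span of the limit for kernels of size $|x|^{-1}$.
\end{enumerate}

This leaves the conservative flows with noise in the super-Coulomb range $d-2<s<d$, which are not covered by the convergence results of \cite{CRS}. As far as we know, the problem is open in the plane, on arbitrary time intervals, for every $s>0$. For $s\geq1$ the planar kernel is not even integrable.

Each of the two standard functionals meets an obstacle. For the modulated energy, It\^o's formula produces $-\sigma Ag$. When $s>d-\alpha$, this is a positive multiple of $|x|^{-s-\alpha}$ near the origin, so it has the wrong sign and is not integrable. For the relative entropy, the error term is a potential
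\begin{equation}
\label{V}
V(x_1,\dots,x_N)=\frac1N\sum_{i\neq j}\phi(x_i,x_j),\qquad|\phi(x,y)|\lesssim|x-y|^{-s},
\end{equation}
which has no exponential moments.

We treat $V$ as a Hardy potential, following an idea of Kinzebulatov \cite{K}. Building on \cite{BJLP}, he considers one particle on the torus with a critical attracting drift $b$. He proves $L^q$ Hardy inequalities with additive constants that are controlled as $q\uparrow\infty$. He then applies them to $u=1+\frac vq$ and obtains in the limit
$$
|\langle b\cdot\nabla v,e^v\rangle|\leq\langle Av,e^v\rangle+c\langle e^v\rangle,
$$
where $\langle\cdot\rangle$ denotes integration over the torus. The limit $N\to\infty$ is not considered in \cite{K}.

We prove a family of inequalities of this kind for the potential \eqref{V}, with constants that depend neither on $q$ nor on $N$. The price of uniformity in $N$ is an entropy term. We cancel it by letting $q$ grow with time, which is possible because the constants do not depend on $q$. The substitution $u=1+\frac vq$ then yields the relative entropy estimate.

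\subsection{Main results}
Throughout the paper,
\begin{equation}
\label{range}
0<s<\frac{d+\alpha}{2}.
\end{equation}
For a probability density $\rho$ on $\Pi^d$ and a function $F$ on $(\Pi^d)^N$, put
$$
\langle F\rangle_\rho:=\int F\rho^{\otimes N}dx,\qquad \Ent_\rho(F):=\langle F\log F\rangle_\rho-\langle F\rangle_\rho\log\langle F\rangle_\rho.
$$
Let $A_N:=\sum_{i=1}^NA_{x_i}$ and
$$
\mathcal D_q(u):=\big\langle qu^{q-1}A_Nu-A_Nu^q\big\rangle_\rho.
$$
Our estimates contain a remainder
$$
\delta_N:=\left\{
\begin{array}{ll}
0,&s<\alpha,\\
C_\gamma N^{-\gamma},&s\geq\alpha.
\end{array}
\right.
$$
Here $\gamma>0$ is any number with $\gamma(s-\alpha)<d+\alpha-2s$. In particular, $\gamma$ is arbitrary if $s=\alpha$. The constant $C_\gamma$ depends on $\gamma$ and on the same parameters as the constant $c$ of the statement in which it appears.

\begin{theorem}[Many-particle Hardy inequality]
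\label{thm1}
Let $\rho$ be a probability density with $\ell^{-1}\leq\rho\leq\ell$. Let $\phi$ be a bounded symmetric Borel function such that
$$
|\phi(x,y)|\leq|x-y|^{-s},\qquad\int\phi(x,y)\rho(y)dy=0\quad\text{for all }x,
$$
and define $V$ by \eqref{V}. For every $\varepsilon>0$ there is $c=c(d,\alpha,s,\ell,\varepsilon)$ such that, for all $N\geq2$, $q\geq2$ and smooth $u>0$,
\begin{equation}
\label{hardy}
\langle Vu^q\rangle_\rho\leq\varepsilon\mathcal D_q(u)+c\Big(\Ent_\rho(u^q)+\langle u^q\rangle_\rho+\delta_N\|u\|_\infty^q\Big).
\end{equation}
Consequently, for all smooth $v$,
\begin{equation}
\label{hardy_exp}
\langle Ve^v\rangle_\rho\leq\varepsilon\big\langle e^vA_Nv-A_Ne^v\big\rangle_\rho+c\Big(\Ent_\rho(e^v)+\langle e^v\rangle_\rho+\delta_N\|e^v\|_\infty\Big).
\end{equation}
\end{theorem}

Now let $\rho$ be a smooth solution of \eqref{pde} on $[0,T]\times\Pi^d$ with $\langle\rho_0\rangle=1$. Fix $\ell$ and $M_\ast>0$ such that, on $[0,T]$,
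$$
\ell^{-1}\leq\rho_t\leq\ell,\qquad M(t):=\|\nabla^2\log\rho_t\|_\infty\leq M_\ast.
$$

\begin{theorem}[Estimate with a moving exponent]
\label{thm2}
{\rm(\textit{i})} For a.e.\ initial configuration, \eqref{sys} has a unique global solution, and the vortices never collide. The operators $P_tu(x):=\mathbb E_xu(X_t)$ preserve the Lebesgue measure.

{\rm(\textit{ii})} There is $c=c(d,\alpha,s,\sigma,\kappa,J,\ell,M_\ast)$ such that, for all $N\geq2$, $q\geq2$, $t\leq T$ and Borel $0\leq u\leq1$,
\begin{equation}
\label{contr}
\big\langle(P_tu)^q\big\rangle_{\rho_0}\leq e^3\Big(\big\langle u^{\lambda(t)q}\big\rangle_{\rho_t}+\delta_N\Big)^{\frac1{\lambda(t)}},\qquad\lambda(t):=\exp\Big(c\int_0^tM(\tau)d\tau\Big).
\end{equation}
\end{theorem}

Let $f_N(t)$ be the density of $X_t=(X^1_t,\dots,X^N_t)$ and let $f_{N,k}(t)$ be the density of the first $k$ vortices. Set
$$
H_N(t):=\int f_N(t)\log\frac{f_N(t)}{\rho_t^{\otimes N}}\,dx,\qquad\theta:=\frac1{2\lambda(T)}.
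$$
Note that we do not divide $H_N$ by $N$.

\begin{corollary}[Propagation of chaos]
\label{cor1}
The following holds for $t\leq T$ and $1\leq k\leq N$. The constant $C$ depends only on $\lambda(T)$, $\gamma$ and the parameters listed in Theorem \ref{thm2}.

{\rm(\textit{i})} If $f_N(0)=\rho_0^{\otimes N}$, then for every Borel set $E\subset(\Pi^d)^N$
\begin{equation}
\label{contig}
\mathbb P(X_t\in E)\leq5\big(\langle\one_E\rangle_{\rho_t}+\delta_N\big)^\theta,
\end{equation}
and
\begin{equation}
\label{tv}
\|f_{N,k}(t)-\rho_t^{\otimes k}\|_{1}\leq C\Big(\sqrt{k/N}+\delta_N^\theta\Big).
\end{equation}

{\rm(\textit{ii})} If $f_N(0)=\rho_0^{\otimes N}$ and $s\leq\alpha$, then $H_N(t)\leq C$, and the term $\delta_N^\theta$ in \eqref{tv} can be dropped.

{\rm(\textit{iii})} If $s<\alpha$, then $H_N(t)\leq\lambda(t)\big(H_N(0)+3\big)$ for every initial density $f_N(0)$.
\end{corollary}

For Brownian noise no assumption on the limiting equation is needed.

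\begin{corollary}[Brownian vortices]
\label{cor2}
Let $\alpha=2$, $0<s<1+\frac d2$, and let $\rho_0$ be a smooth positive probability density. Then \eqref{pde} has a global smooth solution, and Corollary \ref{cor1} holds for all $t\geq0$ with $C$ and $\theta>0$ independent of time. In particular, if $d=2$, $0<s<2$ and $f_N(0)=\rho_0^{\otimes N}$, then
$$
\sup_{N\geq2}\,\sup_{t\geq0}H_N(t)<\infty.
$$
\end{corollary}

\subsection{Remarks}
1.~Corollary \ref{cor2} settles the problem on the two-dimensional torus. In higher dimensions it settles only a part of it. The super-Coulomb exponents that we reach are $1<s<\frac52$ for $d=3$, $2<s<3$ for $d=4$, and $3<s<\frac72$ for $d=5$. We prove nothing for $\frac{d+\alpha}2\leq s<d$, and we do not treat the whole space.

2.~The SQG equation, $d=2$, $s=1$, satisfies \eqref{range} for every $0<\alpha\leq2$. So Corollary \ref{cor1} derives it from \eqref{sys} for as long as the solution stays smooth. In the critical case $\alpha=1$, smooth periodic solutions are global \cite{KNV}, and $H_N$ is bounded in $N$ on every finite time interval. Positivity of $\rho$ is no restriction. Indeed, if $\vartheta$ solves \eqref{pde} and has mean zero, then $1+\vartheta/a$ solves it with the kernel $aK$, and is positive for large $a$.

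3.~Condition \eqref{range} is used twice. It says that $|x|^{-s}\in H^{-\alpha/2}$. For $s>\alpha$ it also ensures that a certain distance is negligible. The pair potential $N^{-1}|x|^{-s}$ is below the Hardy weight $|x|^{-\alpha}$ down to the distance $r=N^{-1/(s-\alpha)}$. The part of $V$ that comes from closer pairs has mean of order at most $Nr^{d-s}$, which tends to zero exactly under \eqref{range}. That part is responsible for $\delta_N$.

4.~By \eqref{contig} and Hoeffding's inequality, the averages $\frac1N\sum_i\varphi(X^i_t)$, with $\varphi$ bounded, are within $O(N^{-1/2})$ of $\langle\varphi\rho_t\rangle$ in probability. This holds in the whole range \eqref{range}, and it is the order of their fluctuations already at $t=0$.

\subsection{Further discussion}
(\textit{i}) We take three things from \cite{K}: the use of Hardy inequalities that are uniform in $q$, the substitution $u=1+\frac vq$, and the use of the $L^\infty$ bound on solutions for the part of a potential that the dispersion cannot absorb. We do not need the sharp constant of \cite{K}, because the law of large numbers makes our potential small. So we can afford the Stroock--Varopoulos inequality.

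(\textit{ii}) Several other ingredients have known sources. The reduction to a doubly centred potential \eqref{V}, and its control by entropy through exponential moments, are due to Jabin and Wang \cite{JW}. Entropy dissipation was used to control close pairs in \cite{FHM}, and in \cite{Sa} for stable noise. Many-particle Hardy inequalities were applied to singular particle systems in \cite{K2}. The backward equation was used for mean-field limits in \cite{BDJ}. Splitting a function into its average in one variable and the rest is common for Bose gases, see e.g.\ \cite{KP}. The time-dependent exponent goes back to Gross \cite{G}.

(\textit{iii}) For $\alpha<2$ and $s\leq d-\alpha$, the It\^o term of the modulated energy has a favourable sign. One may expect the method of \cite{RS} to extend to that range, which includes critical SQG. The range $s>d-\alpha$ is the one where that sign is lost.

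\bigskip

\section{Notations and auxiliary results used in the proofs}

1.~For functions on $\Pi^d$ we write $\langle f\rangle:=\int_{\Pi^d}f\,dx$, $\langle f,h\rangle:=\langle fh\rangle$ and
$$
\mathcal E(w):=\|A^{\frac12}w\|_2^2,\qquad\|f\|_-:=\|A^{-\frac12}f\|_2\quad\text{if }\langle f\rangle=0.
$$
The smallest non-zero eigenvalue of $A$ exceeds $1$, so $\|w-\langle w\rangle\|_2^2\leq\mathcal E(w)$.

\medskip

2.~Put $G:=(1+A)^{-1}$. This is the convolution with an even non-negative function of integral $1$. We will use the Sobolev embeddings
\begin{align}
\|f\|_-&\leq C\|f\|_p,&&p>\tfrac{2d}{d+\alpha},\quad\langle f\rangle=0,\label{sob1}\\
\|Gf\|_{C^\mu}&\leq C\|f\|_p,&&\tfrac d\alpha<p<\infty,\label{sob2}
\end{align}
where $\mu=\mu(d,\alpha,p)\in\,]0,1[$. The next standard lemma uses $GW$ as a Lyapunov function for a potential $W$.

\begin{lemma}
\label{lem_lyap}
If $0\leq W\in L^\infty$, $\omega$ is smooth and $\langle\omega\rangle=0$, then
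$$
\langle W\omega^2\rangle\leq2\|GW\|_\infty\,\mathcal E(\omega).
$$
\end{lemma}

\begin{proof}
Since $2\omega(x)\omega(y)\leq\omega(x)^2+\omega(y)^2$, we have $\langle W\omega,G(W\omega)\rangle\leq\|GW\|_\infty\langle W\omega^2\rangle$. By the Cauchy--Schwarz inequality,
$$
\langle W\omega^2\rangle^2\leq\langle W\omega,G(W\omega)\rangle\,\langle(1+A)\omega,\omega\rangle\leq2\|GW\|_\infty\langle W\omega^2\rangle\,\mathcal E(\omega).\qedhere
$$
\end{proof}

3.~The form $\mathcal D_q$ dominates a quadratic form, uniformly in $q$.

\begin{lemma}
\label{lem_breg}
If $\rho\geq\ell^{-1}$, $q\geq2$ and $u>0$ is smooth on $\Pi^d$, then
$$
\big\langle(qu^{q-1}Au-Au^q)\rho\big\rangle\geq2\ell^{-1}\mathcal E(u^{\frac q2}).
$$
\end{lemma}

\begin{proof}
The function $qu^{q-1}Au-Au^q$ is non-negative. For $\alpha=2$ it equals $q(q-1)u^{q-2}|\nabla u|^2$. For $\alpha<2$ it is the integral in $y$ of the Bregman divergence
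$$
u(y)^q-u(x)^q-qu(x)^{q-1}\big(u(y)-u(x)\big)\geq0
$$
against the jump kernel of $A$. So the left-hand side is at least $\ell^{-1}q\langle Au,u^{q-1}\rangle$. It remains to apply the Stroock--Varopoulos inequality $\langle Au,u^{q-1}\rangle\geq\frac{4(q-1)}{q^2}\mathcal E(u^{q/2})$, see \cite{LS}.
\end{proof}

4.~Recall the variational formula for entropy. For $F\geq0$ and bounded $S$,
\begin{equation}
\label{dv}
\langle SF\rangle_\rho\leq\Ent_\rho(F)+\langle F\rangle_\rho\log\langle e^S\rangle_\rho,
\end{equation}
and $\Ent_\rho(F)$ is the smallest number for which this holds for all bounded $S$.

\medskip

5.~Let $\xi_1,\dots,\xi_n$ be independent centred random vectors in a separable Hilbert space, with $\|\xi_j\|\leq L$. By \cite[Theorem 3.5]{P}, $\mathbb P(\|\sum\xi_j\|\geq y)\leq2e^{-y^2/(2nL^2)}$. Integrating in $y$, we get
\begin{equation}
\label{pinelis}
\mathbb E\exp\Big(\frac{\|\sum\xi_j\|^2}{4nL^2}\Big)\leq3.
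\end{equation}

6.~Fix a smooth function $\chi$ with $\chi(t)=t$ for $t\leq1$, $0\leq\chi'\leq1$, and $\chi'(t)=0$ for $t\geq2$. Put
$$
g_n:=n\chi(g/n),\qquad K_n:=J\nabla g_n.
$$
The kernel $K_n$ is smooth, odd and divergence-free, and $K_n=K$ on $\{g\leq n\}$. Also,
\begin{equation}
\label{gn}
g\wedge n\leq g_n\leq g,\qquad|\nabla g_n|\leq|\nabla g|\one_{\{g\leq2n\}},\qquad\|g_n-g\|_1\to0.
\end{equation}
Let $X^{(n)}$ be the solution of \eqref{sys} with $K_n$ in place of $K$, and let $P^{(n)}_t$ be its semigroup. The generator is $-\sigma A_N+b\cdot\nabla$, where
$$
b_i(x):=\frac1N\sum_{j\neq i}K_n(x_i-x_j).
$$
Since $b$ is smooth and divergence-free, $P^{(n)}_t$ preserves smoothness and the Lebesgue measure.

\bigskip

\section{Proof of Theorem \ref{thm1}}

We first prove an inequality for one particle. It will be applied with the other $N-1$ particles frozen.

\begin{proposition}
\label{prop1}
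Let $\ell^{-1}\leq\rho\leq\ell$ and $\nu>0$. Let $v=v'+v''$, where $v'$, $v''$ are bounded, $\langle v\rho\rangle=0$ and $\|G|v'|\|_\infty\leq\nu$. Then, for every smooth $w$,
$$
\langle vw^2\rho\rangle\leq3\ell\nu\,\mathcal E(w)+2\langle|v''|w^2\rho\rangle+\Big(\nu^{-1}\|v\rho\|_-^2+2\ell^2\|v''\|_1\Big)\langle w^2\rho\rangle.
$$
\end{proposition}

\begin{proof}
Write $w=\bar w+\omega$ with $\bar w:=\langle w\rangle$. Then $\bar w^2\leq\ell\langle w^2\rho\rangle$ and $\mathcal E(\omega)=\mathcal E(w)$. Since $\langle v\rho\rangle=0$,
$$
\langle vw^2\rho\rangle=2\bar w\langle v\rho,\omega\rangle+\langle v'\omega^2\rho\rangle+\langle v''\omega^2\rho\rangle.
$$
The first term is at most
$$
2|\bar w|\,\|v\rho\|_-\mathcal E(w)^{\frac12}\leq\ell\nu\,\mathcal E(w)+\nu^{-1}\|v\rho\|_-^2\langle w^2\rho\rangle.
$$
The second is at most $2\ell\nu\,\mathcal E(w)$, by Lemma \ref{lem_lyap}. In the third we use $\omega^2\leq2w^2+2\bar w^2$.
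\end{proof}

We turn to the theorem. Below, $C$ denotes constants that depend only on $d,\alpha,s,\ell,\varepsilon$, while $C_\gamma$ may also depend on $\gamma$. Probabilities refer to the measure $\rho^{\otimes N}dx$. Put
$$
w:=u^{\frac q2},\qquad\nu:=\frac{\varepsilon}{2\ell^2},\qquad v_i(x):=\frac1N\sum_{j\neq i}\phi(x,x_j).
$$
Then $V=\sum_iv_i(x_i)$. The function $v_i$ depends on $\hat x_i:=(x_j)_{j\neq i}$, and $\langle v_i\rho\rangle=0$ by the symmetry of $\phi$.

\medskip

\textit{Step 1.~}We choose two radii $r<R$. Fix $R\in\,]0,\frac14[$ so that
\begin{equation}
\label{R}
\ell\int_{|z|<R}|z|^{-s}dz\leq\frac\nu{16}.
\end{equation}
If $s<\alpha$, put $r:=0$. If $s\geq\alpha$, put
$$
r:=RN^{-\beta},\qquad\beta:=\frac{1+\gamma}{d-s}.
$$
In the second case $Nr^{d-s}\leq N^{-\gamma}$, and our condition on $\gamma$ says that $\beta(s-\alpha)<1$. Set
$$
W(z):=|z|^{-s}\one_{\{r\leq|z|<R\}},\qquad\zeta:=GW,\qquad\varphi_i:=\frac1N\sum_{j\neq i}\zeta(\cdot-x_j).
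$$
We call $\hat x_i$ \emph{good} if $\|\varphi_i\|_\infty\leq\frac\nu2$, and \emph{bad} otherwise.

\medskip

\textit{Step 2.~}Let us show that bad configurations are absent or rare.

(a) Let $s<\alpha$. Take $\frac d\alpha<p<\frac ds$. By \eqref{sob2}, $\|\zeta\|_\infty\leq C\|W\|_p$, which tends to zero with $R$. We decrease $R$ so that $\|\zeta\|_\infty\leq\frac\nu2$. Then every configuration is good.

(b) Let $s\geq\alpha$. Take $p>\frac d\alpha$ so close to $\frac d\alpha$ that $\eta:=1-\beta(s-\frac dp)>0$. Since $sp>d$, \eqref{sob2} gives
$$
\|\zeta\|_{C^\mu}\leq C_\gamma r^{\frac dp-s}\leq C_\gamma N^{1-\eta}=:L.
$$
Fix $x\in\Pi^d$. The variables $\zeta(x-x_j)$ are independent and take values in $[0,L]$. Their means do not exceed $\ell\langle W\rangle\leq\frac\nu{16}$. Using $e^t\leq1+2t$ on $[0,1]$, we obtain
$$
\mathbb P\Big(\varphi_i(x)>\frac\nu4\Big)\leq e^{-\frac{N\nu}{4L}}\,\mathbb E\,e^{N\varphi_i(x)/L}\leq e^{-\frac{N\nu}{4L}+\frac{N\nu}{8L}}=e^{-\frac{N\nu}{8L}}.
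$$
Since $\|\varphi_i\|_{C^\mu}\leq L$, there is a net of at most $C_\gamma N^{d/\mu}$ points such that $\|\varphi_i\|_\infty$ exceeds the maximum of $\varphi_i$ over the net by at most $\frac\nu4$. Hence
\begin{equation}
\label{bad}
\mathbb P(\hat x_i\text{ is bad})\leq C_\gamma N^{d/\mu}\exp(-N^\eta/C_\gamma)\leq C_\gamma N^{-1-\gamma}.
\end{equation}

\medskip

\textit{Step 3.~}We split $v_i$. Define
$$
m(x):=\int_{|x-y|\geq R}\phi(x,y)\rho(y)dy,\qquad\xi(x,y):=\phi(x,y)\one_{\{|x-y|\geq R\}}-m(x).
$$
Since $\phi$ is centred, $-m(x)$ equals the same integral taken over $\{|x-y|<R\}$. So $|m|\leq\frac\nu{16}$ by \eqref{R}. Also, $|\xi|\leq2R^{-s}$ and $\int\xi(x,y)\rho(y)dy=0$. We have
$$
v_i=v_i^0+v_i^1+\frac{N-1}Nm+e_i,\qquad e_i(x):=\frac1N\sum_{j\neq i}\xi(x,x_j),
$$
where $v_i^0$ collects the terms of $v_i$ with $|x-x_j|<r$, and $v_i^1$ those with $r\leq|x-x_j|<R$. Put
$$
v':=v_i^1+\frac{N-1}Nm+e_i\one_{\{|e_i|\leq\nu/4\}},\qquad v'':=v_i^0+e_i\one_{\{|e_i|>\nu/4\}}.
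$$
Then
$$
G|v'|\leq\varphi_i+\frac\nu{16}+\frac\nu4,\qquad|v''|\leq|v_i^0|+\frac4\nu e_i^2,\qquad\|v_i^0\|_1\leq Cr^{d-s}.
$$

Let $\hat x_i$ be good. Then $\|G|v'|\|_\infty\leq\nu$, so Proposition \ref{prop1} applies to $w$ as a function of $x_i$. We estimate $w^2$ by $\|w\|^2_\infty$ in the two terms that contain $v_i^0$. This gives
\begin{equation}
\label{good}
\int v_iw^2\rho\,dx_i\leq\frac{2\varepsilon}\ell\,\mathcal E\big(w(\cdot,\hat x_i)\big)+C\int S_iw^2\rho\,dx_i+Cr^{d-s}\|w\|_\infty^2,
\end{equation}
where
$$
S_i:=\|v_i\rho\|_-^2+\|e_i\|_2^2+e_i(x_i)^2.
$$
If $\hat x_i$ is bad, we simply bound the left-hand side of \eqref{good} by $\ell\|v_i\|_1\|w\|_\infty^2\leq C\|w\|_\infty^2$.

Now we integrate in $\hat x_i$ against $\rho^{\otimes(N-1)}$ and sum over $i$. By Lemma \ref{lem_breg}, Step 2 and the choice of $r$,
\begin{equation}
\label{sum}
\langle Vw^2\rangle_\rho\leq\varepsilon\mathcal D_q(u)+C\Big\langle w^2\sum_iS_i\Big\rangle_\rho+\delta_N\|w\|_\infty^2.
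\end{equation}

\medskip

\textit{Step 4.~}Unlike $V$, the sum $\sum_iS_i$ has an exponential moment that is bounded in $N$. To see this, let $\mathsf H_-$ be the Hilbert space of mean zero distributions with the norm $\|\cdot\|_-$. In $\mathsf H:=\mathsf H_-\oplus L^2\oplus\mathbb R$ consider the vectors
$$
\Xi(x,y):=\big(\phi(\cdot,y)\rho(\cdot),\ \xi(\cdot,y),\ \xi(x,y)\big).
$$
By \eqref{range}, there is $p$ with $\frac{2d}{d+\alpha}<p<\frac ds$. The norms $\|\phi(\cdot,y)\rho\|_p$ are bounded uniformly in $y$. So, by \eqref{sob1}, $\|\Xi\|_{\mathsf H}\leq L_0$, where $L_0$ depends only on $d,\alpha,s,\ell,\varepsilon$. Moreover,
$$
\int\Xi(x,y)\rho(y)dy=0,\qquad S_i=\Big\|\frac1N\sum_{j\neq i}\Xi(x_i,x_j)\Big\|_{\mathsf H}^2.
$$
We apply \eqref{pinelis} conditionally on $x_i$ and get $\langle\exp(NS_i/4L_0^2)\rangle_\rho\leq3$. By convexity,
$$
\Big\langle\exp\Big(\frac1{4L_0^2}\sum_iS_i\Big)\Big\rangle_\rho\leq\frac1N\sum_i\Big\langle\exp\frac{NS_i}{4L_0^2}\Big\rangle_\rho\leq3.
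$$
Therefore, by \eqref{dv},
$$
\Big\langle w^2\sum_iS_i\Big\rangle_\rho\leq4L_0^2\Big(\Ent_\rho(w^2)+\langle w^2\rangle_\rho\log3\Big).
$$
Together with \eqref{sum}, this proves \eqref{hardy} with some $c\geq1$ that does not depend on $\gamma$.

\medskip

\textit{Step 5.~}Take $u=1+\frac vq$ in \eqref{hardy}, with $q>\|v\|_\infty$. Then $qu^{q-1}A_Nu=u^{q-1}A_Nv$. As $q\uparrow\infty$, both $u^{q-1}$ and $u^q$ converge to $e^v$ with all derivatives. We obtain \eqref{hardy_exp}.\hfill\qed

\bigskip

\section{Proof of Theorem \ref{thm2}}

\subsection*{Proof of (\textit{i})} Here $N$ and $T$ are fixed, and constants may depend on them. Put
$$
\mathcal H_n:=\sum_{i<j}g_n(x_i-x_j),\qquad\Psi_n:=\log\log(e+\mathcal H_n).
$$
We have $b_i=\frac1NJ\nabla_i\mathcal H_n$ with $J$ antisymmetric, so $b\cdot\nabla\Psi_n=0$. By \eqref{gn}, $g_n\geq g/2$ wherever $\nabla g_n\neq0$. Hence, by \eqref{kernel},
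$$
|\nabla\Psi_n|\leq C\sum_{i<j}\frac1{|x_i-x_j|\log(e+|x_i-x_j|^{-1})}.
$$
The right-hand side is square integrable because $d\geq2$. It follows that $\sup_n\|\Psi_n\|_{W^{1,2}}<\infty$, and so $\sup_n\int\Psi_nA_N\Psi_n\,dx<\infty$.

We now use the forward-backward martingale decomposition of Lyons and Zheng \cite{LZ}. Start $Y:=X^{(n)}$ from the Lebesgue measure. Then $Y$ is stationary, and $\hat Y_t:=Y_{(T-t)-}$ has the generator $-\sigma A_N-b\cdot\nabla$. Since $b\cdot\nabla\Psi_n=0$, the process
$$
\mathcal M_t:=\Psi_n(Y_t)-\Psi_n(Y_0)+\sigma\int_0^tA_N\Psi_n(Y_\tau)d\tau
$$
is a martingale. So is the process $\hat{\mathcal M}_t$ given by the same formula for $\hat Y$. Both have second moment $2\sigma T\int\Psi_nA_N\Psi_n\,dx$ at time $T$. For each $t$, almost surely,
$$
2\big(\Psi_n(Y_t)-\Psi_n(Y_0)\big)=\mathcal M_t+\hat{\mathcal M}_{T-t}-\hat{\mathcal M}_T.
$$
By Doob's inequality and the right continuity of $Y$,
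$$
\sup_n\mathbb E\sup_{t\leq T}\Psi_n(X^{(n)}_t)^2<\infty.
$$

Let $\Omega_n$ be the event that $\sup_{t\leq T}\max_{i\neq j}g(X^{(n),i}_t-X^{(n),j}_t)<n$. Outside of $\Omega_n$ we have $\sup_{t\leq T}\Psi_n(X_t^{(n)})\geq\log\log(e+n)$. So $\mathbb P(\Omega_n)\to1$.

On $\Omega_n$, the process $X^{(n)}$ solves \eqref{sys} on $[0,T]$ without collisions. Since $K$ is locally Lipschitz off the origin, on this event $X^{(n)}$ coincides with any other solution and with $X^{(n')}$ for $n'>n$. Thus the events $\Omega_n$ increase, and $\mathbb P_x(\Omega_n)\to1$ for a.e.\ $x$. This gives existence, uniqueness and the absence of collisions. It also gives
\begin{equation}
\label{conv}
P^{(n)}_tu\to P_tu\quad\text{a.e., for every bounded Borel }u.
\end{equation}
In particular, $P_t$ preserves the Lebesgue measure.

\subsection*{Proof of (\textit{ii})} We may assume that $\delta_N\leq1$, since otherwise \eqref{contr} is obvious. Fix $n$, $t\leq T$ and a smooth function $0<u\leq1$. Put
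$$
u_\tau:=P^{(n)}_{t-\tau}u,\qquad\psi:=\log\rho_\tau,\qquad0\leq\tau\leq t.
$$
Then $u_\tau$ is smooth, $0<u_\tau\leq1$, and $\partial_\tau u_\tau=\sigma A_Nu_\tau-b\cdot\nabla u_\tau$.

\medskip

\textit{Step 1.~}By \eqref{pde},
$$
\partial_\tau\rho^{\otimes N}=-\sigma A_N\rho^{\otimes N}-\rho^{\otimes N}\sum_i(K\ast\rho)(x_i)\cdot\nabla\psi(x_i).
$$
Since ${\rm div\,}b=0$, we also have
$$
-\langle b\cdot\nabla u_\tau^q\rangle_{\rho_\tau}=\Big\langle u_\tau^q\sum_ib_i\cdot\nabla\psi(x_i)\Big\rangle_{\rho_\tau}.
$$
Therefore, for a fixed exponent $q$,
\begin{equation}
\label{ident}
\frac d{d\tau}\langle u_\tau^q\rangle_{\rho_\tau}=\sigma\mathcal D_q(u_\tau)-\langle\Phi u_\tau^q\rangle_{\rho_\tau},\qquad\Phi:=-\sum_i\big(b_i-(K\ast\rho)(x_i)\big)\cdot\nabla\psi(x_i).
\end{equation}

\textit{Step 2.~}We bring $\Phi$ to the form \eqref{V}, as in \cite{JW}. Put
$$
a(x,y):=-\tfrac12K_n(x-y)\cdot\big(\nabla\psi(x)-\nabla\psi(y)\big),\qquad\bar a(x):=\int a(x,y)\rho(y)dy.
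$$
Since $K_n$ is odd, $a$ is symmetric and
$$
-\sum_ib_i\cdot\nabla\psi(x_i)=\frac1N\sum_{i\neq j}a(x_i,x_j).
$$
Since ${\rm div\,}K_n=0$ and $\rho\nabla\psi=\nabla\rho$,
$$
\bar a=-\tfrac12(K_n\ast\rho)\cdot\nabla\psi,\qquad\langle\bar a\rho\rangle=0.
$$
So the function $\phi_0(x,y):=a(x,y)-\bar a(x)-\bar a(y)$ is bounded, symmetric and centred with respect to $\rho$, and
$$
\Phi=\frac1N\sum_{i\neq j}\phi_0(x_i,x_j)-\frac2N\sum_i\bar a(x_i)+\sum_i\big((K-K_n)\ast\rho\big)(x_i)\cdot\nabla\psi(x_i).
$$
By \eqref{gn}, the last sum is bounded on $[0,T]\times(\Pi^d)^N$ by a number $\eta_n$ that tends to zero as $n\to\infty$, for fixed $N$. By \eqref{kernel} and \eqref{gn}, there is $c_1=c_1(d,s,\kappa,J,\ell)$ such that
$$
|\phi_0(x,y)|\leq c_1M(\tau)|x-y|^{-s},\qquad2|\bar a|\leq c_1M(\tau).
$$
We apply Theorem \ref{thm1} to $\phi_0/(c_1M(\tau))$ with $\varepsilon=\sigma/(c_1M_\ast)$; if $M(\tau)=0$, then $\phi_0=0$. As $u_\tau\leq1$, we obtain, for all $q\geq2$,
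\begin{equation}
\label{Phi}
\langle\Phi u_\tau^q\rangle_{\rho_\tau}\leq\sigma\mathcal D_q(u_\tau)+cM(\tau)\Big(\Ent_{\rho_\tau}(u_\tau^q)+\langle u_\tau^q\rangle_{\rho_\tau}+\delta_N\Big)+\eta_n\langle u_\tau^q\rangle_{\rho_\tau}.
\end{equation}
The constant $c$ does not depend on $q$, $N$, $n$, $\gamma$ or $\tau$. We use it in the definition of $\lambda$.

\medskip

\textit{Step 3.~}Now we let the exponent move. Put
$$
I(\tau):=\big\langle u_\tau^{\lambda(\tau)q}\big\rangle_{\rho_\tau}.
$$
Since $\lambda'=cM\lambda$, differentiation of the exponent adds to \eqref{ident} the term
$$
cM\big\langle u_\tau^{\lambda q}\log u_\tau^{\lambda q}\big\rangle_{\rho_\tau}=cM\Big(\Ent_{\rho_\tau}(u_\tau^{\lambda q})+I\log I\Big).
$$
We use \eqref{Phi} with $\lambda q$ in place of $q$. The entropies cancel, and
$$
I'\geq cM\,(I\log I-I-\delta_N)-\eta_nI.
$$
Put $\tilde I:=I+\delta_N\leq2$. Then $\tilde I\log\tilde I-I\log I\leq(1+\log2)\delta_N\leq2\tilde I$, so
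$$
\tilde I'\geq cM\,(\tilde I\log\tilde I-3\tilde I)-\eta_n\tilde I.
$$
Thus $y:=\log\tilde I-3$ satisfies $(y/\lambda)'\geq-\eta_n$. Hence $y(0)\leq y(t)/\lambda(t)+\eta_nt$, which gives
$$
\big\langle(P_t^{(n)}u)^q\big\rangle_{\rho_0}\leq e^{3+\eta_nt}\Big(\big\langle u^{\lambda(t)q}\big\rangle_{\rho_t}+\delta_N\Big)^{\frac1{\lambda(t)}}.
$$
The operator $P_t^{(n)}$ is an $L^1$ contraction, so this extends by approximation to all Borel $0\leq u\leq1$. It remains to let $n\to\infty$, using \eqref{conv}.\hfill\qed

\bigskip

\section{Proof of Corollary \ref{cor1}}

(\textit{i}) We have
$$
\mathbb P(X_t\in E)=\langle P_t\one_E\rangle_{\rho_0}\leq\big\langle(P_t\one_E)^2\big\rangle_{\rho_0}^{\frac12}.
$$
So \eqref{contig} follows from \eqref{contr} with $q=2$, since $\lambda(t)\leq\lambda(T)$ and $e^{3/2}<5$.

To prove \eqref{tv}, let $\varphi$ be a Borel function on $(\Pi^d)^k$ with $|\varphi|\leq1$. Put $n:=\lfloor N/k\rfloor\geq N/2k$ and
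$$
F(x):=\frac1n\sum_{j=0}^{n-1}\varphi(x_{jk+1},\dots,x_{jk+k})-\int\varphi\rho_t^{\otimes k}dx.
$$
By Hoeffding's inequality, $\langle\one_{\{|F|>y\}}\rangle_{\rho_t}\leq2e^{-ny^2/2}$. The law of $X_t$ is exchangeable, and $|F|\leq2$. Hence
\begin{align*}
\Big|\int\varphi\,\big(f_{N,k}(t)-\rho_t^{\otimes k}\big)dx\Big|&=|\mathbb EF(X_t)|\leq\int_0^2\mathbb P\big(|F(X_t)|>y\big)dy\\
&\quad(\text{we apply \eqref{contig}})\\
&\leq5\int_0^2\big(2e^{-\theta ny^2/2}+\delta_N^\theta\big)dy\leq C\Big(\sqrt{k/N}+\delta_N^\theta\Big).
\end{align*}
Taking the supremum over $\varphi$, we get \eqref{tv}.

\medskip

(\textit{ii}) Since $P_t$ preserves the Lebesgue measure, $f_N(t)\leq\ell^N$. So $h:=f_N(t)/\rho_t^{\otimes N}\leq\ell^{2N}$. By Markov's inequality, $\langle\one_{\{\log h>y\}}\rangle_{\rho_t}\leq e^{-y}$. Therefore, by \eqref{contig},
$$
H_N(t)=\mathbb E\log h(X_t)\leq\int_0^{2N\log\ell}\mathbb P\big(\log h(X_t)>y\big)dy\leq\frac5\theta+10N\delta_N^\theta\log\ell.
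$$
If $s<\alpha$, then $\delta_N=0$. If $s=\alpha$, then $\gamma$ is arbitrary and $\theta$ does not depend on it. Choosing $\gamma=1/\theta$, we get $\delta_N^\theta\leq C/N$. Both assertions follow.

\medskip

(\textit{iii}) Here $\delta_N=0$, so \eqref{contr} is homogeneous and holds for all bounded $u\geq0$. Take $u=1+\frac vq$ with $v$ bounded. Then $P_tu=1+\frac{P_tv}q$. Letting $q\uparrow\infty$, we obtain, with $\lambda=\lambda(t)$,
$$
\big\langle e^{P_tv}\big\rangle_{\rho_0}\leq e^3\big\langle e^{\lambda v}\big\rangle_{\rho_t}^{\frac1\lambda}.
$$
Hence, by \eqref{dv},
$$
\int\lambda v\,f_N(t)\,dx=\lambda\int(P_tv)f_N(0)\,dx\leq\lambda\big(H_N(0)+3\big)+\log\big\langle e^{\lambda v}\big\rangle_{\rho_t}.
$$
Since $v$ is arbitrary, the variational formula gives $H_N(t)\leq\lambda(H_N(0)+3)$.\hfill\qed

\bigskip

\section{Proof of Corollary \ref{cor2}}

The constants of Theorem \ref{thm2} and Corollary \ref{cor1} depend on $\rho$ and $T$ only through $\ell$, $M_\ast$ and $\int_0^TM$. So it suffices to construct a smooth solution that stays between $\min\rho_0$ and $\max\rho_0$ and converges to $1$ exponentially fast in $C^2$. Relaxation estimates of this kind are proved in \cite{CRS} for Riesz potentials. We include an argument that covers all kernels \eqref{kernel}.

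Let $1+\vartheta$ be the solution of \eqref{pde} with the smooth kernel $K_n$ and the initial datum $\rho_0$. It is global and smooth, and
$$
\partial_t\vartheta-\sigma\Delta\vartheta+{\rm div}\big(\vartheta\,J\nabla(g_n\ast\vartheta)\big)=0,\qquad\langle\vartheta\rangle=0.
$$
The velocity is divergence-free. Hence $\min\rho_0\leq1+\vartheta\leq\max\rho_0$ and $\|\vartheta_t\|_2\leq e^{-\sigma t}\|\vartheta_0\|_2$. For every $m\geq1$,
\begin{equation}
\label{Hm}
\frac12\frac d{dt}\|\nabla^m\vartheta\|_2^2+\sigma\|\nabla^{m+1}\vartheta\|_2^2\leq C\big\|\nabla^m\big(\vartheta\,\nabla(g_n\ast\vartheta)\big)\big\|_2\,\|\nabla^{m+1}\vartheta\|_2.
\end{equation}

Given $\eta>0$, choose $n_0$ so that $\|g_n-g_{n_0}\|_1\leq\eta$ for $n\geq n_0$. Put $\Theta:=(g_n-g_{n_0})\ast\vartheta$. By the Gagliardo--Nirenberg product inequality, and then by the Young and Poincar\'e inequalities,
\begin{align*}
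\|\nabla^m(\vartheta\nabla\Theta)\|_2&\leq C\big(\|\Theta\|_\infty\|\vartheta\|_{H^{m+1}}+\|\vartheta\|_\infty\|\Theta\|_{H^{m+1}}\big)\\
&\leq C\eta\|\vartheta_0\|_\infty\|\nabla^{m+1}\vartheta\|_2.
\end{align*}
Since $g_{n_0}$ is smooth and $\vartheta$ is bounded, interpolation gives
$$
\big\|\nabla^m\big(\vartheta\,\nabla(g_{n_0}\ast\vartheta)\big)\big\|_2\leq C_\eta\|\vartheta\|_{H^m}\leq\eta\|\nabla^{m+1}\vartheta\|_2+C'_\eta\|\vartheta\|_2.
$$
We fix $\eta$ sufficiently small and obtain from \eqref{Hm}
$$
\frac d{dt}\|\nabla^m\vartheta\|_2^2+\sigma\|\nabla^{m+1}\vartheta\|_2^2\leq C_m\|\vartheta\|_2^2,\qquad n\geq n_0.
$$
By the Poincar\'e and Gronwall inequalities, $\|\vartheta_t\|_{H^m}\leq C_me^{-\sigma t/2}$ uniformly in $n\geq n_0$.

The equation gives bounds on the time derivatives as well. So a subsequence converges, with all derivatives, to a global smooth solution $\rho$ of \eqref{pde}. This solution obeys the same bounds, and hence $M(t)\leq Ce^{-\sigma t/2}$.

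Finally, if $d=\alpha=2$, then \eqref{range} reads $0<s<2=\alpha$. So the last assertion follows from Corollary \ref{cor1}(\textit{iii}).\hfill\qed

\end{document}
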